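\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ass}[theorem]{Assumption}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\thr}[1]{\xleftrightarrow{#1}}

\title{The infrared bound for long-range Ising model, percolation\\ and self-avoiding walk without a small parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study self-avoiding walk, percolation and the Ising model on $\Z^d$ with couplings that are at least $c|x|^{-d-\alpha}$ at large distances. We prove the infrared bound, uniformly in the subcritical phase, if $d>2\alpha$ for self-avoiding walk and the Ising model, and if $d>3\alpha$ for percolation. Neither a spread-out parameter nor reflection positivity is needed. For power-law couplings with $\alpha\le2$ this covers all dimensions above the upper critical one, and the bound becomes an asymptotic equality as $k\to0$. For the Ising model we also prove an averaged infrared bound whenever $d>\alpha$, and the pointwise bound in $d=1$ for all $\alpha<1$.
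\end{abstract}

\section{Introduction}

\subsection{Motivation and overview}

Put $s=2$ for self-avoiding walk and the Ising model, and $s=3$ for percolation. Heydenreich, van der Hofstad and Sakai \cite[Theorem 1.1]{HHS} considered couplings that decay as $|x|^{-d-\alpha}$ and are spread out over a range $L$. For $d>s(\alpha\wedge2)$ and $L$ sufficiently large, they proved the infrared bound
\begin{equation}\label{e:HHS}
\hat G_z(k)=\frac{1+O(L^{-d})}{\chi(z)^{-1}+\tau(z)[1-\hat D(k)]}.
\end{equation}
A large $L$ makes the lace expansion converge. By universality it should have no bearing on the order of magnitude of $\hat G_z(k)$.

We remove the condition on $L$ when $d>s\alpha$. For $\alpha\le2$ this is the whole range of dimensions in \cite{HHS}, and in that case we also replace $O(L^{-d})$ by an error that vanishes as $k\to0$. The idea is to expand only in bonds longer than a scale $r$, which is chosen according to $k$. The shorter bonds may be strongly coupled, and they enter only through correlation inequalities. The expansion parameter is a negative power of $r$.

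\subsection{The model}

\subsubsection{The step distribution}
Let $D$ be a probability distribution on $\Z^d$ with $D(0)=0$ and $D(x)=D(-x)$. For $\alpha>0$ we use two conditions:
\begin{itemize}
\item[(D1)] there are $c>0$ and $l\ge1$ such that $D(x)\ge c|x|^{-d-\alpha}$ for $|x|\ge l$;
\item[(D2)] there is $C$ such that $D(x)\le C|x|^{-d-\alpha}$ for $x\ne0$.
\end{itemize}
The power-law example of \cite{HHS}, $D(x)\propto(|x/L|\vee1)^{-d-\alpha}$, satisfies both for every $L$. We write $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$ for $k\in[-\pi,\pi)^d$, and integrals over this torus are normalized.

\subsubsection{Two-point function and susceptibility}
A \emph{kernel} is an even summable function $K\colon\Z^d\to[0,\infty)$ with $K(0)=0$. Its two-point function $G[K](x)$ is defined as follows.
\begin{itemize}
\item \emph{Self-avoiding walk:} the sum of $\prod_iK(\omega_i-\omega_{i-1})$ over self-avoiding walks $\omega$ from $0$ to $x$.
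\item \emph{Percolation} ($K\le1$): the probability that $0\leftrightarrow x$, when bonds $\{a,b\}$ are independently occupied with probability $K(a-b)$.
\item \emph{Ising model:} the infinite-volume limit, with free boundary conditions, of $\langle\sigma_0\sigma_x\rangle$ for the weight $\exp(\frac12\sum_{a,b}K(a-b)\sigma_a\sigma_b)$.
\end{itemize}
In each case $G[K]$ is increasing in $K$. Put
\[
\chi[K]=\|G[K]\|_1,\qquad G_z=G[zD],\qquad \chi(z)=\chi[zD],\qquad z_c=\sup\{z:\chi(z)<\infty\}.
\]
Under (D1) with $\alpha<d$, it is standard that $0<z_c<\infty$, and that $\chi(z)\uparrow\infty$ and $G_z\uparrow G_{z_c}$ as $z\uparrow z_c$.

For the Ising model, \cite{HHS} has $\tanh(zD)$ where we have $zD$. This changes the denominators below by a bounded factor. In Theorem~\ref{t:main}(iii) it changes them by $O(|k|^2)$, which the error term absorbs.

\subsection{Results}

Constants may depend on the model, $D$ and $\alpha$, but not on $z$ or $k$. We write $f\asymp g$ if $f/g$ lies between two positive constants.

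\begin{theorem}[Infrared bound]\label{t:main}
Assume (D1) with $d>s\alpha$. There are $C,k_0>0$ such that the following hold for all $z\in[0,z_c)$.
\begin{enumerate}
\item[(i)] For all $k$,
\[
|\hat G_z(k)|\le\frac{C}{\chi(z)^{-1}+z[1-\hat D(k)]}.
\]
\item[(ii)] For $|k|\le k_0$, and for all $k$ in percolation and the Ising model,
\[
\hat G_z(k)\ge\frac{C^{-1}}{\chi(z)^{-1}+z[1-\hat D(k)]}.
\]
\item[(iii)] If (D2) also holds and $\alpha\le2$, then for $0<|k|\le k_0$,
\[
\hat G_z(k)=\frac{1+O(\varepsilon(k))}{\chi(z)^{-1}+z[1-\hat D(k)]}.
\]
Here $\varepsilon(k)=|k|^\kappa$ for some $\kappa>0$ if $\alpha<2$, and $\varepsilon(k)=1/\log(1/|k|)$ if $\alpha=2$.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) require no upper bound on $D$ and no regularity. They also cover finite-variance models with $2<\alpha<d/s$.

\begin{cor}[Bubble/Triangle condition]\label{c:bubble}
Assume (D1) with $d>s\alpha$. Then $G_{z_c}\in\ell^2$ and $G_{z_c}^{*s}(0)<\infty$. Theorem~\ref{t:main} holds at $z=z_c$ for almost every $k$, with $\chi(z_c)^{-1}=0$.
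\end{cor}

The mean-field critical exponents follow from this by the known implications collected in \cite[Section 1.3]{HHS}.

For the Ising model we can also go to and below the upper critical dimension $2\alpha$.

\begin{theorem}[Ising model in low dimensions]\label{t:low}
Consider the Ising model, and assume (D1) with $0<\alpha<d$.
\begin{enumerate}
\item[(i)] For all $z<z_c$, $\rho>0$ and $R\ge1$,
\[
\int_{|k|\le\rho}\hat G_z(k)\,dk\le C\rho^{d-\alpha},\qquad \sum_{|x|\le R}G_{z_c}(x)\le CR^\alpha.
\]
\item[(ii)] Let $d=1$. Suppose that $D(x)>0$ for $x\ne0$ and that $|x|^{1+\alpha}D(x)\to c_D\in(0,\infty)$. Then the bound of Theorem~\ref{t:main}(i) holds for all $z<z_c$ and all $k$.
\end{enumerate}
\end{theorem}

\subsection{Discussion and related work}

The lace expansion results \cite{HHS,CS15,CS19,Liu} for long-range models all assume that the coupling is sufficiently spread out. Duminil-Copin, Markar, Panis and Slade \cite{DMPS} treat finite-range models using the classical differential inequalities behind our Assumption~\ref{a:diff}. They too need a small parameter.

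The closest work on \textbf{percolation} is by Hutchcroft \cite{H1,H2}. He considers couplings that are regular functions of a norm. For $d>3\alpha$ he obtains the volume tail and scaling limits with no small parameter, and for $\alpha<2$ he obtains pointwise estimates on $G_{z_c}(x)$. Differentiating in a cut-off scale, and bounding the cut-off susceptibility by a bootstrap, are his ideas. Our Proposition~\ref{p:chi} is a version of that step, and he points out in \cite{H1} that it also applies to \textbf{self-avoiding walk} and the Ising model. We therefore claim little novelty for the bubble and triangle conditions. However, estimates on the size of $G_z(x)$ do not give Theorem~\ref{t:main}. When $|k|$ is much larger than the inverse correlation length, the theorem asserts almost complete cancellation in a sum of size $\chi(z)$. This cancellation is proved in Section~\ref{s:exp}. To our knowledge Theorem~\ref{t:main} is new for all three models.

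For the \textbf{Ising model}, reflection positivity gives the upper bound $\hat G_z(k)\le1/(z[1-\hat D(k)])$ in every dimension, but only for special couplings \cite{FSS,FILS}. Theorem~\ref{t:low} does not use it. Part (i) is the Ising counterpart of Hutchcroft's bound for percolation \cite{H22}, with a different proof. Our proof is a comparison with mean-field theory in the spirit of Lebowitz and Penrose \cite{LP}, based on Lorentz's rearrangement inequality \cite{Lor}. Part (ii) combines a Gaussian decomposition with the Ding--Song--Sun inequality \cite{DSS}, as Bauerschmidt and Dagallier \cite{BD} did for log-Sobolev inequalities.

One expects Theorem~\ref{t:main}(i) for every $D$ of full-dimensional support when $d>2s$. We do not prove this. The case $2s<d\le s\alpha$ and the finite-range case remain outside our method, and the latter includes nearest-neighbor percolation in $d=7$. For the Ising model with $2\le d\le2\alpha$ we obtain at most the averaged bound.

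\section{A general framework}\label{s:frame}

In Sections \ref{s:frame}--\ref{s:exp} we assume (D1) with $d>s\alpha$, and put
\[
\delta=\frac ds-\alpha>0,\qquad p=\frac s{s-1}.
\]
We fix $k$ and, unless stated otherwise, $z\in[z_c/2,z_c)$.

\subsection{Cutting off the long bonds}

Let $\varphi\ge0$ be a non-zero smooth even function supported in $\{1\le|x|\le2\}$. For $t\ge t_*$ define
\[
L_t(x)=\ell_t\,\frac{\varphi(x/t)}{\sum_y\varphi(y/t)},\qquad \ell_t=\lambda t^{-\alpha-1}.
\]
By (D1) we can fix $t_*$ large and $\lambda$ small so that $\int_{t_*}^\infty L_t\,dt\le z_cD/4$. We have
\begin{equation}\label{e:L}
\|L_t\|_1=\ell_t,\qquad \|L_t\|_\infty\le C\ell_tt^{-d},\qquad |\hat L_t(q)|\le C\ell_t(1+t|q|)^{-d-1},
\end{equation}
where the last bound follows by summation by parts. For $t_*\le r\le t\le\infty$ let
\[
K_t=zD-\int_t^\infty L_u\,du,\qquad S_{r,t}=K_t-K_r.
\]
Then $zD/2\le K_t\le zD$, and $K_t(x)=zD(x)$ for $|x|\le t$. From now on subscripts refer to the scale:
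\[
G_t=G[K_t],\qquad \chi_t=\chi[K_t],\qquad g_t=\hat G_t(k).
\]
In particular $g_\infty=\hat G_z(k)$ and $\chi_\infty=\chi(z)$. We also put $\mu=1-\hat D(k)$.

\subsection{Two assumptions}

A \emph{path} is an increasing family of kernels with bounded susceptibility, whose derivative $\dot K$ is piecewise continuous in $\ell^1$.

\begin{ass}[Differential inequalities]\label{a:diff}
Along every path, $G=G[K]$ is absolutely continuous, and $H=G*\dot K*G-\dot G$ satisfies almost everywhere
\[
0\le H\le\|\dot K\|_\infty\,\chi^2\,G^{*s}.
\]
\end{ass}

\begin{ass}[Long bonds act as random walk steps]\label{a:long}
For every $N\ge1$ there are $C_N$ and $r_N$ with the following property. If $r_N\le r\le T\le\infty$ and $|g_t|\le Nr^\alpha$ for all $t\in[r,T]$, then
\[
\big|g_T-g_r-g_r\hat S_{r,T}(k)\,g_T\big|\le C_Nr^{\alpha-\delta}.
\]
\end{ass}

The point of the second assumption is that the error does not depend on $\chi_T$, which may be arbitrarily large.

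\begin{prop}\label{p:ass}
Both assumptions hold for all three models.
\end{prop}

The first assumption has two consequences.

\begin{prop}[Cut-off susceptibility]\label{p:chi}
There are $M\ge1$ and $t_0\ge t_*$ such that, for $t_0\le r<\infty$ and $r\le t\le\infty$,
\begin{gather}
\chi_r\le Mr^\alpha,\qquad \ell_r\chi_r\le\alpha r^{-1}+Cr^{-1-s\delta},\label{e:chi}\\
\chi_r^{-1}-\chi_t^{-1}=\hat S_{r,t}(0)+O(r^{-\alpha-s\delta}),\label{e:chi2}\\
\|G_t\|_p\le C,\qquad \|S_{r,t}*G_t\|_p\le Cr^{-\alpha-\delta}.\label{e:lp}
\end{gather}
\end{prop}

\begin{prop}[Small wave numbers]\label{p:Q}
There is $c_0>0$ such that, if $t_0\le r\le\infty$ and $\chi_r\mu\le c_0$, then $g_r\ge\chi_r/2$ and
\[
Q_r:=g_r^{-1}-\chi_r^{-1}\asymp\mu.
\]
Under (D2) we have in addition
\[
Q_r=\hat K_r(0)-\hat K_r(k)+O(\nu),\qquad \nu=\sum_{x\ne0}[1-\cos(k\cdot x)]\,|x|^{-d-\alpha-s\delta}.
\]
\end{prop}

\subsection{Completion of the argument and organization of proofs}

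\begin{lemma}[Bootstrap]\label{l:boot}
Fix $\eta\in(0,1]$. If $r$ is sufficiently large and $1-g_r\hat S_{r,t}(k)\ge\eta$ for all $t\in[r,\infty]$, then
\[
g_\infty=\frac{g_r+O(r^{\alpha-\delta})}{1-g_r\hat S_{r,\infty}(k)},
\]
with constants depending on $\eta$.
\end{lemma}

\begin{proof}
Take $N=4M/\eta$, so that $|g_r|\le Nr^\alpha/2$. If $|g_t|\le Nr^\alpha$ on $[r,T]$, then Assumption~\ref{a:long} gives
\[
|g_T|\le\eta^{-1}(Mr^\alpha+C_Nr^{\alpha-\delta})\le Nr^\alpha/2.
\]
By continuity, the hypothesis of that assumption holds with $T=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} subject to Propositions \ref{p:ass}--\ref{p:Q}]
\emph{Small $k$.} If $\chi(z)\mu\le c_0$, then $g_\infty^{-1}=\chi(z)^{-1}+Q_\infty$, and Proposition~\ref{p:Q} applies with $r=\infty$.

Otherwise define $r$ by $Mr^\alpha\mu=c_0$. This $r$ is large if $k_0$ is small. Since $\chi(z)>Mr^\alpha$, the bounds \eqref{e:chi}--\eqref{e:chi2} give $\chi_r\asymp r^\alpha$. Proposition~\ref{p:Q} then gives $g_r\asymp r^\alpha$ and $Q_r\asymp r^{-\alpha}$. By \eqref{e:chi2}, for all $t\ge r$,
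\begin{equation}\label{e:den}
g_r^{-1}-\hat S_{r,t}(k)=\chi_t^{-1}+Q_r+\big[\hat S_{r,t}(0)-\hat S_{r,t}(k)\big]+O(r^{-\alpha-s\delta})\ge cr^{-\alpha}.
\end{equation}
Hence Lemma~\ref{l:boot} applies. Together with \eqref{e:den} it yields
\begin{equation}\label{e:final}
g_\infty^{-1}=\big(1+O(\mu^{\delta/\alpha})\big)\Big(\chi(z)^{-1}+Q_r+\hat S_{r,\infty}(0)-\hat S_{r,\infty}(k)\Big).
\end{equation}
In the first case \eqref{e:final} holds with $r=\infty$.

Since $0\le\hat S_{r,\infty}(0)-\hat S_{r,\infty}(k)\le z\mu$, parts (i) and (ii) follow for $|k|\le k_0$. Under (D2), the last factor in \eqref{e:final} equals $\chi(z)^{-1}+z\mu+O(\nu)$. If $\alpha<2$, then $\mu\asymp|k|^\alpha$ and $\nu=O(|k|^{\alpha+\kappa})$ for small $\kappa$. If $\alpha=2$, then $\mu\asymp|k|^2\log(1/|k|)$ and $\nu=O(|k|^2)$. This proves (iii).

\emph{Large $k$.} Let $|k|>k_0$. The support of $D$ generates $\Z^d$, so $\mu\asymp1$. By \eqref{e:L} and \eqref{e:chi}, $|g_r\hat S_{r,t}(k)|\le C/(rk_0)$. Lemma~\ref{l:boot} with a fixed large $r$ gives $|g_\infty|\le C$, which is (i).

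For (ii), let $\cC$ be the cluster of $0$, taken in the free FK representation in the Ising case. Translation invariance gives
\[
\hat G_z(k)=\E\Big[|\cC|^{-1}\Big|\sum_{x\in\cC}e^{ik\cdot x}\Big|^2\Big]\ge\P(\cC=\{0\}).
\]
For the Ising model the right side is at least $e^{-2z_c}$. For percolation it equals $\prod_x(1-zD(x))$. Let $x_*$ maximize $D$, and put $t=t_0\vee|x_*|$. Connections along $\Z x_*$ show that $(1-zD(x_*))^{-1}\le\chi_t\le C$. So the product is bounded below.

\emph{Small $z$.} For $z<z_c/2$ we have $\chi(z)\asymp1$, which gives (i). Lemma~\ref{l:path} below, for the linear path from $0$ to $zD$, gives $\hat G_z(k)^{-1}=\chi(z)^{-1}+O(\mu)$ for small $k$. The lower bound for large $k$ follows as above.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:bubble}]
By \eqref{e:lp} and monotone convergence, $G_{z_c}\in\ell^p\subset\ell^2$. Young's inequality gives $G_{z_c}^{*s}(0)\le\|G_{z_c}\|_p^s$. Finally $G_z\to G_{z_c}$ in $\ell^2$, so $\hat G_z\to\hat G_{z_c}$ almost everywhere along a subsequence.
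\end{proof}

Section~\ref{s:cut} verifies Assumption~\ref{a:diff} and proves Propositions \ref{p:chi} and \ref{p:Q}. Section~\ref{s:exp} verifies Assumption~\ref{a:long}, which completes the proof of Proposition~\ref{p:ass}. Section~\ref{s:low} proves Theorem~\ref{t:low} and is independent of the others.

\section{The cut-off two-point function}\label{s:cut}

\subsection{The differential inequalities}

The following bounds are classical. They are derived in finite volume, where the error terms are bounded using the infinite-volume $G$. Their integrated forms pass to the limit by monotone convergence. In each model we finish with $\|G*\dot K*G\|_\infty\le\|\dot K\|_\infty\chi^2$.

For self-avoiding walk, $\dot G(x)$ is the sum over $a,b$ of $\dot K(b-a)$ times the weight of disjoint pairs of walks $0\to a$ and $b\to x$. Thus $H$ counts intersecting pairs. Splitting both walks at a common point gives
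\begin{equation}\label{e:H2}
0\le H\le(G*\dot K*G)(0)\;G*G.
\end{equation}

For the Ising model, $H(x)=-\frac12\sum_{a,b}\dot K(a-b)\,\cU_4(0,x,a,b)$, where $\cU_4$ is the fourth joint cumulant of the spins. The Lebowitz and tree-diagram inequalities \cite{Leb,Aiz} state that $0\le-\cU_4(x_1,\dots,x_4)\le2\sum_y\prod_iG(x_i-y)$. They give \eqref{e:H2} again.

For percolation, Russo's formula and the BK inequality give $H\ge0$. Conditioning on the cluster of $0$, as in \cite{AN}, shows that the probability that $(a,b)$ is pivotal for the connection from $0$ to $x$ is at least
\[
G(a)G(x-b)-\sum_{w,y}G(w)G(a-w)G(y-w)G(y-b)G(x-y).
\]
Hence $H\le G*[G\cdot(G*\dot K*G)]*G$. This proves Assumption~\ref{a:diff}.

\subsection{The susceptibility}

\begin{proof}[Proof of Proposition \ref{p:chi}]
Summing the bounds of Assumption~\ref{a:diff} over $x$ gives
\[
\ell_u\big(1-Cu^{-d}\chi_u^s\big)\le-\frac{d}{du}\frac1{\chi_u}\le\ell_u.
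\]
Let $M=1\vee(3\alpha/\lambda)$, and suppose that $\chi_u\le Mu^\alpha$ for all $u\ge r$. Then $u^{-d}\chi_u^s\le Cu^{-s\delta}$. Integration gives \eqref{e:chi2}, and in particular
\[
\chi_r^{-1}\ge\frac\lambda\alpha r^{-\alpha}(1-Cr^{-s\delta}).
\]
If $r\ge t_0$ with $t_0$ large and independent of $z$, this implies $\chi_r\le\frac23Mr^\alpha$. The supposition is true for all sufficiently large $r$, because $\chi_u\le\chi(z)<\infty$. By continuity it is true for all $r\ge t_0$. This proves \eqref{e:chi} and \eqref{e:chi2}.

By interpolation, $\|L_u\|_p\le C\ell_uu^{-d/s}$. Therefore
\[
\|\dot G_u\|_p\le\chi_u^2\|L_u\|_p\le Cu^{-1-\delta},\qquad\text{so}\qquad\|G_t-G_r\|_p\le Cr^{-\delta}.
\]
Taking $r=t_0$ gives the first bound in \eqref{e:lp}. The second follows from
\[
\|S_{r,t}*G_t\|_p\le\|S_{r,t}\|_p\,\chi_r+\|S_{r,t}\|_1\|G_t-G_r\|_p.\qedhere
\]
\end{proof}

\subsection{Small wave numbers}

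\begin{lemma}\label{l:path}
Consider a path from $0$ to $K'$, parametrized by $u\ge0$. Put
\[
m(u)=\sum_x[1-\cos(k\cdot x)]\dot K(x),\qquad \theta(u)=6\|\dot K\|_\infty\chi^{s+1},
\]
and let $\Omega(u)$ be the integral of $\theta$ over the part of the path after $u$. If $e^{\Omega(0)}\chi[K']\int m\le\frac12$, then $\hat G[K'](k)\ge\chi[K']/2$ and
\[
\int m\,e^{-\Omega}\,du\le\frac1{\hat G[K'](k)}-\frac1{\chi[K']}\le\int m\,e^{\Omega}\,du.
\]
\end{lemma}

\begin{proof}
Along the path write $g=\hat G(k)$ and $Q=g^{-1}-\chi^{-1}$. Initially $g=\chi=1$. While $g\ge\chi/2$ we have $Q\ge0$ and
\[
\dot Q-m=\hat H(0)\big(g^{-2}-\chi^{-2}\big)-g^{-2}\big(\hat H(0)-\hat H(k)\big).
\]
The first term lies in $[0,\theta Q]$, since $g^{-2}-\chi^{-2}\le3Q/\chi$. For the second term, Assumption~\ref{a:diff} gives
\[
0\le\hat H(0)-\hat H(k)\le\|\dot K\|_\infty\chi^2(\chi^s-g^s)\le s\|\dot K\|_\infty\chi^{s+1}(\chi-g),
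\]
and $(\chi-g)/g^2\le2Q$. Thus $|\dot Q-m|\le\theta Q$.

Gronwall's lemma now gives $\chi Q\le\frac12$, that is, $g\ge2\chi/3$. By continuity $g\ge\chi/2$ along the whole path. Integrating the inequality for $\dot Q$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:Q}]
Go linearly from $0$ to $K_{t_0}$, and then follow $K_t$ up to $t=r$. On the second part, $\theta(t)\le Ct^{-1-s\delta}$ by \eqref{e:L} and \eqref{e:chi}. Hence $\Omega(0)\le C$. Also $\int m=\hat K_r(0)-\hat K_r(k)\in[z\mu/2,z\mu]$. Lemma~\ref{l:path} gives the first claim.

Under (D2), use a different path. For $j=0,1,\dots$ in turn, switch on $K_r$ linearly on the shell $2^j\le|x|<2^{j+1}$. During stage $j$ the kernel is at most $K_{2^{j+1}\vee t_0}$. So $\chi\le C2^{j\alpha}$, while $\|\dot K\|_\infty\le C2^{-j(d+\alpha)}$. Therefore $\Omega\le C2^{-js\delta}$ during stage $j$. Lemma~\ref{l:path} gives
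\[
Q_r=\sum_x[1-\cos(k\cdot x)]K_r(x)\big(1+O(|x|^{-s\delta})\big).\qedhere
\]
\end{proof}

\section{The expansion in the long bonds}\label{s:exp}

Fix $N$, $r$ and $T$ as in Assumption~\ref{a:long}, with $r$ large. Write $G=G_T$, $g=g_T$ and $S=S_{r,T}$. In this section constants may depend on $N$.

\subsection{A contraction argument}

For self-avoiding walk and percolation we carry out one step of the lace expansion \cite{BS,HS}, cutting only at long bonds.

Let $F(v,A)$ be a function of a site $v$ and a finite set $A$. We say that $\psi\ge0$ \emph{dominates} $F$ if
\[
|F(v,A)|\le\sum_{y\in A}(G*\psi)(y-v)\qquad\text{for all $v$ and $A$.}
\]
In both models we shall derive an identity
\begin{equation}\label{e:exp}
\Theta(v,A)=\big[1+\hat S'(k)g\big]\,\Pi(v,A)-R(v,A)
\end{equation}
with the following properties.
\begin{enumerate}
\item[(a)] $\Theta$ is dominated by $\chi(z)\one_{\{0\}}$, and $\Theta(0,\{0\})=g$.
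\item[(b)] $\|S'-S\|_1\le Cr^{-\alpha-\delta}$.
\item[(c)] $\Pi$ is dominated by some $\psi_0$ with $\|\psi_0\|_1\le Cr^\alpha$, and $\Pi(0,\{0\})=g_r+O(r^{\alpha-\delta})$.
\item[(d)] If $\psi$ dominates $\Theta$, then $R$ is dominated by some $\psi_1$ with $\|\psi_1\|_1\le Cr^{-\delta}\|\psi\|_1$.
\end{enumerate}

These properties imply Assumption~\ref{a:long}. Indeed, $|g|\le Nr^\alpha$ gives $|1+\hat S'(k)g|\le C$. Let $b$ be the infimum of $\|\psi\|_1$ over all $\psi$ that dominate $\Theta$. It is finite by (a), and (c) and (d) give $b\le Cr^\alpha+Cr^{-\delta}b$. Hence $b\le Cr^\alpha$ for large $r$. By (d) and $\|G\|_\infty\le C$, it follows that $|R(0,\{0\})|\le Cr^{\alpha-\delta}$. Now \eqref{e:exp} with $v=0$ and $A=\{0\}$ is the required estimate.

\subsection{The expansion for self-avoiding walk}

Declare each step either \emph{short}, with weight $K_r$, or \emph{long}, with weight $S'=S$. Write $W(\omega)$ for the weight of a walk and $u(\omega)$ for its endpoint. Let $\Theta(v,A)$ be the sum of $W(\omega)e^{ik\cdot u(\omega)}$ over self-avoiding walks from $v$ that visit $A$. Splitting at a point of $A$ gives (a), and (b) is trivial.

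Let $\cE$ be the set of those walks that take no long step after their first visit to $A$, and let $\Pi$ be their contribution to $\Theta$. Every other walk splits uniquely into some $\omega\in\cE$, a long step to a site $v'$, and a walk from $v'$ that avoids $\omega$. The sum over the last part is $e^{ik\cdot v'}g-\Theta(v',\omega)$. This proves \eqref{e:exp} with
\[
R(v,A)=\sum_{\omega\in\cE}W(\omega)\sum_{v'}S(v'-u(\omega))\,\Theta(v',\omega).
\]
Property (c) holds with $\psi_0=\chi_r\one_{\{0\}}$, and $\Pi(0,\{0\})=g_r$ exactly.

For (d), put $\phi=S*G*\psi$. By \eqref{e:lp}, $\|\phi\|_2\le Cr^{-\alpha-\delta}\|\psi\|_1$. We have
\[
|R(v,A)|\le\sum_{\omega\in\cE}W(\omega)\sum_{y'\in\omega}\phi(y'-u(\omega)).
\]
Split $\omega$ at $y'$ and at its first visit to $A$, which can occur in either order. This shows that $R$ is dominated by
\[
\psi_1(x)=G(x)\sum_wG_r(w-x)\phi(-w)+\one_{\{0\}}(x)\,\chi_r\sum_wG_r(w)\phi(-w).
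\]
By the Cauchy--Schwarz and Young inequalities,
\[
\|\psi_1\|_1\le2\chi_r\|G\|_2\|\phi\|_2\le Cr^{-\delta}\|\psi\|_1.
\]

\subsection{The expansion for percolation}

Replace each bond by two independent parallel bonds. The \emph{short} one is occupied with probability $K_r$, and the \emph{long} one with probability $S'=S/(1-K_r)$. The two-point function is still $G$. The support of $S$ lies in $\{|x|\ge r\}$, where $K_r\le\frac12$ for large $r$. Hence $S'\le2S$ and $\|S'-S\|_1\le2\|S\|_\infty\|K_r\|_1\le Cr^{-d-\alpha}$, which gives (b).

\paragraph{The identity.}
Write $v\thr Ax$ if $v\leftrightarrow x$ and every occupied path from $v$ to $x$ visits $A$, endpoints included. Put
\[
\Theta(v,A)=\sum_xe^{ik\cdot x}\,\P(v\thr Ax).
\]
The BK inequality gives (a). Let $\cE(v,x;A)$ be the event that $v\thr Ax$ and that no occupied long pivotal bond $(u,v')$ for the connection from $v$ to $x$ satisfies $v\thr Au$. Put
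\[
\Pi(v,A)=\sum_xe^{ik\cdot x}\,\P(\cE(v,x;A)).
\]

Suppose that $v\thr Ax$ but $\cE(v,x;A)$ fails. Then there is exactly one occupied long pivotal bond $(u,v')$ for which $\cE(v,u;A)$ occurs, namely the first one with $v\thr Au$.

Let $\tilde\cC$ be the cluster of $v$ when this bond is made vacant. The bond is pivotal if and only if $u\in\tilde\cC$ and $v'$ is connected to $x$ outside $\tilde\cC$. Condition on $\tilde\cC$ and on the bonds inside it. When $v'\notin\tilde\cC$, this determines $\cE(v,u;A)$. It leaves the long bond $(u,v')$ and the bonds not touching $\tilde\cC$ unconditioned.

For any finite set $B$, the probability that $v'$ is connected to $x$ outside $B$ is $G(x-v')-\P(v'\thr Bx)$, and this vanishes if $v'\in B$. Summing over $x$ therefore gives \eqref{e:exp} with
\[
R(v,A)=\sum_{u,v'}S'(v'-u)\,\E\big[\one_{\cE(v,u;A)}\,\Theta(v',\tilde\cC)\big].
\]
Suppose that $\psi$ dominates $\Theta$, and put $\phi=S'*G*\psi$. Then
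\begin{equation}\label{e:Rperc}
|R(v,A)|\le\sum_{u,y'}\P\big(\cE(v,u;A),\,v\leftrightarrow y'\big)\,\phi(y'-u),\qquad\|\phi\|_{3/2}\le Cr^{-\alpha-\delta}\|\psi\|_1.
\end{equation}

\paragraph{Disjoint paths.}
On $\cE(v,u;A)$, the pivotal bonds of both types divide the connection from $v$ to $u$ into blocks. The entrance and exit of each block are joined by two bond-disjoint paths. Consider the first block in which every path from the entrance $a$ to the exit $w$ visits $A$. All later pivotal bonds are short. In each later block, either some crossing uses only short bonds, or the two disjoint crossings contain a long bond.

Consequently, for some $y\in A$ and $n\ge0$, the following $2n+3$ \emph{pieces} occur disjointly:
\begin{itemize}
\item an initial path from $v$ to $a$;
\item a triangle, made of paths $a\to y$, $y\to w$ and $a\to w$;
\item a chain from $w$ to $u$, in which $n+1$ paths of short bonds alternate with $n$ loops.
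\end{itemize}
Here a loop is a pair of paths with the same endpoints, one of which contains a marked long bond.

By the BK inequality, a short path has weight $G_r$, and a loop has weight $\Sigma=G\cdot(G*S'*G)$. The triangle has weight $G\cdot G^{*2}$ once either $y$ or $w$ is summed over.

\paragraph{Bounds.}
By the Young and H\"older inequalities, each of the sums
\begin{equation}\label{e:young}
\sum f_1\cdot(f_2*f_3),\qquad\sum f_1\cdot(f_2*f_3*f_4)\cdot(f_5*f_6),\qquad\sum(f_1*f_2)\cdot(f_3*f_4)\cdot(f_5*f_6)
\end{equation}
is at most the product of the $\ell^{3/2}$ norms of the functions that appear in it. By the first of these bounds and \eqref{e:lp},
\[
\|G\cdot G^{*2}\|_1\le C,\qquad\|\Sigma\|_1\le Cr^{-\alpha-\delta}.
\]
The chain thus has total weight at most $\sum_n\chi_r(\chi_r\|\Sigma\|_1)^n\le\chi_r(1+Cr^{-\delta})$. This gives $\psi_0$.

When $v=0$ and $A=\{0\}$, all pivotal bonds are short, so the chain alone bounds $\P(\cE(0,u;\{0\}))$ from above. This probability is also at least $G_r(u)$. Hence $|\Pi(0,\{0\})-g_r|\le Cr^{-\delta}\chi_r$, and (c) follows.

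In \eqref{e:Rperc} there is one more disjoint path, from $y'$ to a point $q$ on one of the pieces. Every resulting diagram begins with a line $G$ from $v$, which ends at $a$ or at $q$. It is therefore of the form $(G*\psi')(y-v)$, where $\|\psi'\|_1$ is the sum of the rest of the diagram over all its other vertices, including $y$.

Summing over the pieces after the one containing $q$ replaces $\phi$ by a convolution $\phi'$. The norm $\|\phi'\|_{3/2}$ is at most $\|\phi\|_{3/2}$ times the product of the $\ell^1$ norms of those pieces. After the sum over $y'$, the point $q$ is joined to the end of its own piece by $G*\phi'$. There are four cases.
\begin{itemize}
\item If $q$ is on the initial path, the first sum in \eqref{e:young} gives $C\|\phi'\|_{3/2}$.
\item If $q$ is on a short path, the same sum gives $C\chi_r\|\phi'\|_{3/2}$.
\item If $q$ is on the triangle, we have a cycle of four lines $G$ with the chord $G*\phi'$. The last two sums in \eqref{e:young} give $C\|\phi'\|_{3/2}$.
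\item If $q$ is on a loop, we have the same diagrams with one line of the cycle replaced by $S'*G$. They give $Cr^{-\alpha-\delta}\|\phi'\|_{3/2}$.
\end{itemize}
The earlier pieces contribute their $\ell^1$ norms. In every case, inserting $q$ multiplies our previous bound by at most $C\|\phi\|_{3/2}$. Thus
\[
\|\psi_1\|_1\le C\|\phi\|_{3/2}\sum_{n\ge0}(2n+3)\,\chi_r\,(Cr^{-\delta})^n\le Cr^{-\delta}\|\psi\|_1,
\]
which is (d).

\subsection{The expansion for the Ising model}

Here we use Polchinski's flow equation \cite{Pol} in place of the lace expansion. Let $\cU_n(x_1,\dots,x_n)$ be the joint cumulant of $\sigma_{x_1},\dots,\sigma_{x_n}$, which vanishes for odd $n$. On a finite graph with ferromagnetic couplings, $(-1)^{n/2-1}\cU_n$ is non-negative \cite{Shl} and non-decreasing in every coupling \cite[Theorem 1]{CJN}. The sites need not be distinct.

Along a path, the formula for cumulants of a product gives
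\begin{equation}\label{e:flow}
\dot\cU_n(x)=\frac12\sum_{a,b}\dot K(a-b)\Big[\cU_{n+2}(x,a,b)+\sum_I\cU_{|I|+1}(x_I,a)\,\cU_{n-|I|+1}(x_{I^c},b)\Big],
\end{equation}
where $I$ runs over the subsets of $\{1,\dots,n\}$ of odd size. Below, constants may depend on $n$. The symbol $\sum'$ denotes a sum over even $n_1,n_2\ge4$ with $n_1+n_2=n+2$. It is empty for $n=4$.

\paragraph{Step 1: bounds in $\ell^1$.}
In finite volume, let $U_n=\max_{x_1}\sum_{x_2,\dots,x_n}|\cU_n|$. The term $\cU_{n+2}$ in \eqref{e:flow} has the opposite sign to $\cU_n$, so it can be dropped from an upper bound on $|\cU_n|$. For $n\ge4$ this gives, in integrated form,
\[
\dot U_n\le n\|\dot K\|_1\,\chi\,U_n+C\|\dot K\|_1\sum\nolimits'U_{n_1}U_{n_2}.
\]
On the linear path from $0$ to $K_{t_0}$, Gronwall's lemma and induction on $n$ give $U_n\le C$. Beyond $t_0$, \eqref{e:chi} gives
\begin{equation}\label{e:factor}
\exp\int_u^t\ell_{t'}\chi_{t'}\,dt'\le C(t/u)^\alpha.
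\end{equation}
Hence $U_4(t)\le Ct^{4\alpha}$. For $n\ge6$ we have $3n/2-2>n$, and induction on $n$ gives
\begin{equation}\label{e:Un}
U_n(t)\le Ct^{\alpha(3n/2-2)}.
\end{equation}
These bounds are uniform in the volume. Since $|\cU_n|$ increases with the volume, \eqref{e:Un} and the integrated form of \eqref{e:flow} hold on $\Z^d$.

\paragraph{Step 2: improvement at wave number $k$.}
For $q_1+\dots+q_n=0$, let
\[
\hat\cU_n(q)=\sum_{x_2,\dots,x_n}\cU_n(0,x_2,\dots,x_n)\,e^{i\sum_{j\ge2}q_j\cdot x_j},\qquad q^I=\sum_{i\in I}q_i.
\]
Along $K_t$, equation \eqref{e:flow} becomes
\begin{equation}\label{e:flowk}
\partial_t\hat\cU_n(q)=\frac12\int\hat L_t(q')\,\hat\cU_{n+2}(q,q',-q')\,dq'+\frac12\sum_I\hat L_t(q^I)\,\hat\cU_{|I|+1}(q_I,-q^I)\,\hat\cU_{n-|I|+1}(q_{I^c},q^I).
\end{equation}
For $n\ge4$ and $j\in\{0,1,2\}$, define $V_n^j(t)$ as a supremum of $|\hat\cU_n(q)|$. It is taken over all $q$ if $j=0$, over $q$ with $q_1=\pm k$ if $j=1$, and over $q$ with $(q_1,q_2)=(k,-k)$ if $j=2$. We claim that
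\begin{equation}\label{e:Y}
Y_n^j(t):=\frac{V_n^j(t)}{r^{j\alpha}\,t^{\alpha(3n/2-2-j)}}\le C\qquad\text{for }r\le t\le T.
\end{equation}
By \eqref{e:Un} we know that $Y_n^j(t)\le C(t/r)^{j\alpha}$. This settles $j=0$.

The terms of \eqref{e:flowk} in which $I$ or $I^c$ is a singleton add up to $\hat\cU_n(q)\sum_i\hat L_t(q_i)\hat G_t(q_i)$. The hypothesis $|g_t|\le Nr^\alpha$ bounds this coefficient by $(n-j)\ell_t\chi_t+jN\ell_tr^\alpha$. By \eqref{e:factor}, the integrating factor from $u$ to $t$ is at most $C(t/u)^{(n-j)\alpha}$.

Moreover, $\int|\hat L_t|\le C\ell_tt^{-d}$ by \eqref{e:L}, and $d-2\alpha=2\delta$. Variation of constants therefore gives
\begin{equation}\label{e:Yrec}
Y_n^j(t)\le C+C\int_r^t\Big(\frac ut\Big)^{\alpha(n/2-2)}\Big[u^{-2\delta}Y_{n+2}^j(u)+\sum\nolimits'\sum_{j_1+j_2=j}Y_{n_1}^{j_1}(u)Y_{n_2}^{j_2}(u)\Big]\frac{du}u.
\end{equation}

Fix $j\in\{1,2\}$ and assume \eqref{e:Y} for smaller $j$. Each product in \eqref{e:Yrec} is then either bounded, or at most $CY_{n'}^j$ for some $n'<n$. Suppose that $Y_n^j(t)\le C(t/r)^a$ for all $n$, where $a\ge0$. Put $a'=(a-\delta)\vee0$. We show by induction on $n$ that $Y_n^j(t)\le C(t/r)^{a'}$.
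\begin{itemize}
\item For $n=4$ there are no products, and $\int_r^t(u/r)^{a-2\delta}\,du/u\le C(t/r)^{a'}$.
\item For $n\ge6$ the square bracket is at most $C(t/r)^{a'}$, and the factor in front of it is at most $(u/t)^\alpha$.
\end{itemize}
Starting from $a=j\alpha$, finitely many repetitions reach $a=0$. This proves \eqref{e:Y}.

\paragraph{Step 3: conclusion.}
For $n=2$, equation \eqref{e:flowk} reads $\dot g_t=\hat L_t(k)g_t^2+e_t$. By \eqref{e:Y},
\[
|e_t|\le C\ell_tt^{-d}\,V_4^2(t)\le Cr^{2\alpha}t^{\alpha-d-1},\qquad\text{so}\qquad\int_r^T|e_t|\,dt\le Cr^{\alpha-2\delta}.
\]
The function $\Phi_t=g_t-g_r-g_r\hat S_{r,t}(k)g_t$ vanishes at $t=r$ and satisfies
\[
\dot\Phi_t=\hat L_t(k)\,g_t\,\Phi_t+\big(1-g_r\hat S_{r,t}(k)\big)e_t.
\]
Both $\int_r^T|\hat L_t(k)g_t|\,dt$ and $|g_r\hat S_{r,t}(k)|$ are bounded. Gronwall's lemma gives $|\Phi_T|\le Cr^{\alpha-2\delta}$, which proves Assumption~\ref{a:long}. \qed

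\section{The Ising model in low dimensions}\label{s:low}

We now prove Theorem~\ref{t:low}. We may take $z\in[z_c/2,z_c)$, since $\chi(z)$ is bounded for smaller $z$. Note that $\hat G_z\ge0$ and $\int\hat G_z=1$.

\subsection{The averaged bound}

For an even summable real function $K$, let $P(K)$ be the pressure. This is the limit, over large tori $\mathbb T$ with periodized couplings, of $|\mathbb T|^{-1}\log\sum_\sigma e^{(\sigma,K*\sigma)/2}$. Clearly $|P(K)-P(K')|\le\|K-K'\|_1$. The free state is a translation-invariant Gibbs state. The variational principle therefore gives, for every even summable $B$,
\begin{equation}\label{e:tangent}
\frac12\int\hat B\,\hat G_z\le P(zD+B)-P(zD).
\end{equation}

\begin{lemma}\label{l:mf}
Let $K$ be a kernel, and let $A,A'$ be even and finitely supported. Suppose that $\hat A\ge0$, $a:=\hat A(0)>0$ and $0\le\hat A'\le a$. Then
\[
P(K+A')-P(K+A)\le-\frac12\int\log(1-\hat A'/a).
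\]
\end{lemma}

\begin{proof}
Replacing $A'$ by $(1-\eta)A'$ and letting $\eta\downarrow0$, we may assume $\hat A'<a$. For $h\in\mathbb R^{\mathbb T}$ let
\[
F(h)=\log\sum_\sigma e^{(\sigma,K*\sigma)/2+(h,\sigma)}.
\]
By the FKG inequality, the mixed second derivatives of $F$ are non-negative. Hence $F(h)+F(h')\le F(h\vee h')+F(h\wedge h')$.

List the $|\mathbb T|$ translates of $h$. By repeatedly replacing two neighbors in the list by their minimum and maximum, we can sort the list at all sites at once. The sum of the values of $F$ does not decrease. Every site carries the same multiset of values, so the sorted list consists of the constant fields $h_y\one$, $y\in\mathbb T$. By translation invariance,
\[
F(h)\le\frac1{|\mathbb T|}\sum_yF(h_y\one)\le\Psi+\frac{(h,h)}{2a},\qquad\text{where }\Psi=\sup_{b\in\mathbb R}\Big[F(b\one)-\frac{|\mathbb T|b^2}{2a}\Big].
\]
The partition function for $K+A'$ equals $\E e^{F(h)}$, where $h$ is centered Gaussian with covariance $A'$. It is therefore at most $e^\Psi\prod_q(1-\hat A'(q)/a)^{-1/2}$, with the product over the dual torus.

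On the other hand, $\hat A\ge0$ implies that, for every real $b$,
\[
\frac12(\sigma,A*\sigma)\ge\frac a{2|\mathbb T|}\Big(\sum_x\sigma_x\Big)^2\ge b\sum_x\sigma_x-\frac{|\mathbb T|b^2}{2a}.
\]
So the partition function for $K+A$ is at least $e^\Psi$. Divide the two bounds and let the torus grow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:low}(i)]
For an integer $R\ge2$ put
\[
f(k)=\prod_{j=1}^d\Big(\frac{\sin(Rk_j/2)}{R\sin(k_j/2)}\Big)^2,\qquad a=c_1R^{-\alpha},\qquad\hat A=af,\qquad\hat A'=a(2f-f^2).
\]
Then $0\le A\le aR^{-d}$, and $A$ is supported in $\{\|x\|_\infty<R\}$. By (D1), $K=zD-A\one_{\{|x|\ge l\}}$ is a kernel if $c_1$ is small. Also $\|K+A-zD\|_1\le CR^{-d-\alpha}$.

We have $1-\hat A'/a=(1-f)^2$. Hence \eqref{e:tangent} with $B=A'-A$, together with Lemma~\ref{l:mf}, gives
\[
\frac a2\int f(1-f)\,\hat G_z\le-\int\log(1-f)+CR^{-d-\alpha}\le CR^{-d}.
\]
The last step uses $1-f(k)\ge c\,(1\wedge R^2|k|^2)$ and $\int f=R^{-d}$.

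On the annulus $1/(2R)\le|k|\le1/R$ we have $f(1-f)\ge c$. So the integral of $\hat G_z$ over this annulus is at most $CR^{\alpha-d}$. Summing over dyadic $R$ proves the first bound.

The Fourier transform of $e^{-|x|^2/R^2}$ is at most $CR^de^{-cR^2|k|^2}$. Parseval's identity and the first bound then give $\sum_{|x|\le R}G_z(x)\le CR^\alpha$. Now let $z\uparrow z_c$.
\end{proof}

\subsection{The pointwise bound in one dimension}

\begin{proof}[Proof of Theorem \ref{t:low}(ii)]
Since $\hat G_z\le\chi(z)$ and $1-\hat D(k)\asymp|k|^\alpha$, it suffices to prove $\hat G_z(k)\le C|k|^{-\alpha}$.

We use a new cut-off. Let $\varphi\ge0$ be smooth, even, positive definite and supported in $[-1,1]$. Normalize it so that $\int_0^\infty u^{-2-\alpha}\varphi(1/u)\,du=1$. For a small $\eta>0$ put
\[
S_t(x)=(1-\eta)zc_D\int_t^\infty u^{-2-\alpha}\varphi(x/u)\,du,\qquad K_t(x)=zD(x)-S_t(x)\quad(x\ne0).
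\]
For $x\ne0$ we have $S_t(x)\le(1-\eta)zc_D|x|^{-1-\alpha}$, with equality when $|x|\ge t$. Also $S_t\le Ct^{-1-\alpha}$. So for $t\ge t_0(\eta)$, $K_t$ is a kernel and $K_t(x)\le2\eta zD(x)$ for $|x|\ge t$. Moreover $S_t-S_{2t}$ is positive definite, and
\begin{equation}\label{e:Shat}
0\le\hat S_t(q)\le Ct^{-\alpha}(1+t|q|)^{-4}.
\end{equation}
As before we write $G_t=G[K_t]$ and $\chi_t=\chi[K_t]$.

\medskip\noindent\emph{Step 1: the cut-off model lives on scale $t$.}
Let $B=[-m,m]$. The Simon--Lieb inequality, in the form given in \cite{DT}, implies
\begin{equation}\label{e:SL}
G_t\le G_t\one_B+\pi*G_t,\qquad\pi(w)=\one_{\{w\notin B\}}\sum_{y\in B}G_t(y)K_t(w-y).
\end{equation}
For $R\ge t$, part (i) bounds the average of $\|\pi\|_1$ over $R<m\le2R$ by
\[
CR^\alpha\sum_xK_t(x)\,(1\wedge|x|/R)\le C(t/R)^{1-\alpha}+C\eta,
\]
with $C$ independent of $\eta$. Fix $\eta$ small, and take $R=\lceil C't\rceil$ with $C'$ large. Then $\|\pi\|_1\le\frac12$ for some $m$, and \eqref{e:SL} gives $\chi_t\le Ct^\alpha$.

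The function $\omega(x)=1\wedge|qx|$ is subadditive. On $B$ it is at most $C(t|q|)^\alpha$, and $\sum\omega D\le C|q|^\alpha$. Hence $\sum\omega\pi\le C(t|q|)^\alpha$. Multiplying \eqref{e:SL} by $\omega$ and summing gives
\begin{equation}\label{e:loc}
\sum_x(1\wedge|qx|)\,G_t(x)\le Ct^\alpha(t|q|)^\alpha.
\end{equation}

\medskip\noindent\emph{Step 2: a decomposition of $G_z$.}
Consider the Ising model on a finite interval $\Lambda$, with couplings $K_t$ and an arbitrary real field $h$. The FKG inequality and \cite[Corollary 1.3]{DSS} state that its covariances lie between $0$ and the zero-field correlations. Thus its magnetization $m_t^\Lambda(x;h)$ satisfies
\begin{equation}\label{e:DSS}
0\le\frac{\partial m_t^\Lambda(x;h)}{\partial h_y}=\langle\sigma_x;\sigma_y\rangle\le G_t(x-y).
\end{equation}
Conditioning on spins outside $\Lambda$ changes the field at $y$ by at most $\sum_{w\notin\Lambda}K_t(y-w)$. So $m_t^\Lambda(x;h)$ converges as $\Lambda\uparrow\Z$, uniformly in $h$. The limit $m_t(x;h)$ is translation covariant and obeys the same Lipschitz bound.

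Let $\sigma$ have the free state with couplings $zD$. Let $\xi_t$ be an independent centered Gaussian field with covariance $S_t$. Put
\[
h_t=S_t*\sigma+\xi_t,\qquad W_t(x)=\E\big[m_t(0;h_t)\,m_t(x;h_t)\big],\qquad\Gamma_t=G_z-W_t.
\]
We claim that $0\le\Gamma_t\le G_t$, and that $\gamma_t=W_t-W_{2t}=\Gamma_{2t}-\Gamma_t$ is positive definite.

To see this, make the same construction in $\Lambda$, with $\xi_t-\xi_{2t}$ independent of $\xi_{2t}$. The likelihood of $(h_{2t},h_t-h_{2t})$ given $\sigma$ is proportional to $e^{(h_t,\sigma)-(\sigma,S_t*\sigma)/2}$. So, given this pair, $\sigma$ is an Ising model with couplings $K_t$ and field $h_t$. Likewise, given $h_{2t}$ alone, it has couplings $K_{2t}$ and field $h_{2t}$.

In finite volume, $\Gamma_t$ is therefore an expected conditional covariance, to which \eqref{e:DSS} applies. Also $\gamma_t$ is the covariance of a martingale increment. As $\Lambda\uparrow\Z$, the fields converge in finite-dimensional distributions with bounded second moments. The Lipschitz bound then gives convergence of $W_t$, and the claim follows.

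Since $m_t(0;0)=0$, we have $W_t(0)\le\chi(z)^2\,\E h_t(0)^2\to0$ as $t\to\infty$. By dominated convergence, for every $r\ge t_0$,
\begin{equation}\label{e:dec}
\hat G_z(k)=\hat\Gamma_r(k)+\sum_{j\ge0}\hat\gamma_{2^jr}(k).
\end{equation}

\medskip\noindent\emph{Step 3: decay of $\hat\gamma_t$.}
By \eqref{e:Shat} and part (i),
\[
\E\big(h_t(1)-h_t(0)\big)^2=2\int(1-\cos q)\big(\hat S_t+\hat S_t^2\hat G_z\big)(q)\,dq\le Ct^{-3-\alpha}.
\]
We now use positive definiteness of $W_{2t}$, translation covariance of $m_t$, and the Lipschitz bound:
\begin{equation}\label{e:grad}
\int(1-\cos q)\,\hat\gamma_t(q)\,dq\le\frac12\E\big(m_t(1;h_t)-m_t(0;h_t)\big)^2\le C\chi_t^2\,t^{-3-\alpha}\le Ct^{\alpha-3}.
\end{equation}

Let $t|k|\ge1$, and write $\hat\gamma_t(k)=\rho t^\alpha$. Then $0\le\rho\le C$. Since $|\gamma_t|\le G_t+G_{2t}$, the bound \eqref{e:loc} shows that $\hat\gamma_t(k+q)\ge\rho t^\alpha/2$ for $|q|\le c\rho^{1/\alpha}/t$. For small $c$, these $q$ satisfy $|q|\le|k|/2$.

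As $\hat\gamma_t\ge0$, the bound \eqref{e:grad} gives $k^2\rho^{1+1/\alpha}t^{\alpha-1}\le Ct^{\alpha-3}$. In other words,
\[
\hat\gamma_t(k)\le Ct^\alpha\,(t|k|)^{-2\alpha/(1+\alpha)}.
\]
Because $\alpha<1$, we have $2\alpha/(1+\alpha)>\alpha$. Take $r=t_0\vee|k|^{-1}$ in \eqref{e:dec}. The series is dominated by a geometric one, and $|\hat\Gamma_r(k)|\le\chi_r$. Therefore $\hat G_z(k)\le Cr^\alpha\le C|k|^{-\alpha}$.
\end{proof}

\end{document}
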